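\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=3cm,a4paper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\Orb}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title[THE SCATTERING THRESHOLD FOR GENERALIZED DNLS]{THE SHARP SCATTERING THRESHOLD FOR THE GENERALIZED DERIVATIVE NONLINEAR SCHR\"ODINGER EQUATION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We study large solutions of the generalized derivative nonlinear Schr\"odinger equation
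\[
iu_t+u_{xx}+i|u|^{2\sigma}u_x=0,\quad (t,x)\in\R\times\R,
\]
for $\sigma\geq2$. We prove that its solitary waves, including the algebraic ones, are the sharp threshold for scattering in $H^1(\R)$: below the action of a solitary wave, a solution scatters if and only if it lies in the potential well of that wave. The range $\sigma\geq 2$ is optimal. We also determine the behavior of all solutions in the well at the threshold action, and we show that a solution starting near an exponentially decaying solitary wave scatters once its kinetic energy drops by a fixed amount. The proof rests on a positivity property of a virial functional, which makes up for the lack of Galilean invariance, and on a compactness argument that needs no perturbation theory.
\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of large solutions to the generalized derivative nonlinear Schr\"odinger equation (gDNLS)
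\begin{equation}\label{eq:gdnls}
iu_t+u_{xx}+i|u|^{2\sigma}u_x=0,\quad (t,x)\in\R\times\R.
\end{equation}
For $\sigma=1$, a gauge transformation turns \eqref{eq:gdnls} into the derivative nonlinear Schr\"odinger equation (DNLS), which is completely integrable and $L^2$-critical. For $\sigma>1$, the equation is $L^2$-supercritical and no integrable structure is known. With $\rho:=|u|^2$ and $p:=\im(\bar uu_x)$, the conserved mass, momentum, and energy are
\[
M(u):=\int\rho,\quad P(u):=\int p,\quad E(u):=\int\Bigl(|u_x|^2+\frac{\rho^\sigma p}{\sigma+1}\Bigr).
\]

We first summarize what is known about the Cauchy problem. For DNLS, Wu \cite{Wu} proved global existence in $H^1(\R)$ for mass below $4\pi$. Bahouri and Perelman \cite{BP} used integrability to treat arbitrary mass, and Harrop-Griffiths, Killip, Ntekoume, and Vi\c{s}an \cite{HGKNV} reached $L^2(\R)$. For $\sigma>1$, Hayashi and Ozawa \cite{HO} proved local well-posedness in $H^1(\R)$, and the simulations in \cite{LSS2} show large solutions forming singularities. Bai, Wu, and Xue \cite{BWX} proved that small solutions scatter when $\sigma\geq2$.

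The solitary waves of \eqref{eq:gdnls} are $e^{i\omega t}\phi_{\omega,c}(x-ct)$, where
\begin{equation}\label{eq:profile}
\phi_{\omega,c}(x)=\Phi(x)\exp\Bigl\{\frac{icx}2-\frac{i}{2\sigma+2}\int_0^x\Phi^{2\sigma}\Bigr\}.
\end{equation}
When $c^2<4\omega$, the amplitude $\Phi>0$ is given by
\[
\Phi^{2\sigma}=\frac{(\sigma+1)(4\omega-c^2)}{2\sqrt\omega\cosh\bigl(\sigma\sqrt{4\omega-c^2}\,x\bigr)-c}.
\]
At the endpoint $c=2\sqrt\omega>0$ it is algebraic:
\[
\Phi^{2\sigma}=\frac{2(\sigma+1)c}{1+\sigma^2c^2x^2}.
\]
We call $(\omega,c)$ admissible in these two cases. For fixed admissible parameters we write $\phi=\phi_{\omega,c}$, let $\Orb:=\{e^{i\gamma}\phi(\cdot-y):\gamma,y\in\R\}$, and set
\[
L(u):=\int\Bigl|u_x-\frac{ic}2u\Bigr|^2+\Bigl(\omega-\frac{c^2}4\Bigr)|u|^2,\quad
N(u):=-\int\frac{\rho^\sigma p}{\sigma+1},\quad S:=L-N.
\]
On $H^1(\R)$, the action $S=E-cP+\omega M$ is conserved. The numbers
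\[
L_*:=L(\phi),\qquad d:=S(\phi)=\frac{\sigma}{\sigma+1}L_*
\]
are finite also at the endpoint, although there $\phi\notin L^2(\R)$ when $\sigma\geq2$.

\begin{defn}[Scattering]
A solution $u$ of \eqref{eq:gdnls} scatters forward in time if it exists on $[0,\infty)$ and $\|u(t)-e^{it\partial_x^2}u_+\|_{H^1}\to0$ as $t\to\infty$ for some $u_+\in H^1(\R)$. Scattering backward in time is defined in the same way.
\end{defn}

For $\sigma=1$, all solitary waves are orbitally stable. This is due to Colin and Ohta \cite{CO} when $c^2<4\omega$. The endpoint case was recently settled by Shen, Wu, and Yang \cite{SWY} with the B\"acklund transformation, after a conditional result of Kwon and Wu \cite{KW}. For $\sigma\geq2$ the picture is the opposite: Liu, Simpson, and Sulem \cite{LSS1} showed that every solitary wave with $c^2<4\omega$ is unstable. Their theorem does not say where the nearby solutions go.

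The closest result on this question is that of Fukaya, Hayashi, and Inui \cite{FHI}, who proved that all solutions in the potential well
\[
\W:=\{u\in H^1(\R):S(u)\leq d,\ L(u)\leq L_*\}
\]
are global and bounded in $H^1(\R)$. To our knowledge, their asymptotic behavior was known only for small data. For the power-type Schr\"odinger equation, the analogous problem is solved by the method of Kenig and Merle \cite{KM}; see \cite{DHR,FXC,AN}. Three features of \eqref{eq:gdnls} obstruct that method. There is no Galilean symmetry, so the momentum cannot be normalized to zero. The nonlinearity loses a derivative, which complicates the perturbation theory. Finally, when $\sigma=2$, slowly modulated wave trains obey the mass-critical quintic equation and remain nonlinear however small their amplitude.

Our first theorem determines the scattering solutions below the action $d$.

\begin{thm}\label{thm:main}
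Let $\sigma\geq2$, let $(\omega,c)$ be admissible, and let $u$ be the solution of \eqref{eq:gdnls} with $u(0)=u_0\in H^1(\R)$. Assume that $S(u_0)<d$, or that $c=2\sqrt\omega$ and $S(u_0)\leq d$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $L(u_0)\leq L_*$, then $u\in L^6(\R\times\R)$ and $u$ scatters in both time directions.
\item If $L(u_0)>L_*$, then $u$ scatters in neither time direction.
\end{enumerate}
\end{thm}

The next two theorems concern the threshold and a neighborhood of the solitary wave, where the action may exceed $d$.

\begin{thm}\label{thm:threshold}
Let $\sigma\geq2$ and $c^2<4\omega$. If $S(u_0)=d$ and $L(u_0)<L_*$, then either $u$ scatters in both time directions, or $u$ scatters in one time direction and $\dist_{H^1}(u(t),\Orb)$ decays exponentially in the other. The second alternative occurs for every such $(\omega,c)$.
\end{thm}

\begin{thm}\label{thm:near}
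Let $\sigma\geq2$ and $c^2<4\omega$. For every $\kappa>0$ there exists $\varepsilon>0$ with the following property. If $\dist_{H^1}(u_0,\Orb)<\varepsilon$ and $\|u_x(t_1)\|_{L^2}^2\leq\|\phi'\|_{L^2}^2-\kappa$ at some time $t_1>0$ in the lifespan of $u$, then $u$ scatters forward in time.
\end{thm}

\begin{remark}[Sharpness]
If $u_0$ has the same mass and momentum as a solitary wave $\phi$ and $E(u_0)<E(\phi)$, Theorem~\ref{thm:main} says that $u$ scatters if and only if $\|\partial_xu_0\|_{L^2}<\|\phi'\|_{L^2}$. It also applies to $u_0=a\phi$ for $0<a<1$, so every solitary wave with $c^2<4\omega$ is a limit of scattering data. Part (i) is false for $1\leq\sigma<2$, because there are then solitary waves of arbitrarily small $H^1$ norm \cite{BWX}.
\end{remark}

\begin{remark}[The algebraic threshold]
At the endpoint, $d$ is a constant multiple of $c^{1+1/\sigma}$. For $\sigma=2$ one finds $L_*=\sqrt6\,c^{3/2}$, so $u$ scatters whenever, for some $c>0$,
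\[
\int\Bigl|\partial_xu_0-\frac{ic}2u_0\Bigr|^2\leq\sqrt6\,c^{3/2}
\quad\text{and}\quad
E-cP+\frac{c^2}4M\leq\frac{2\sqrt6}3c^{3/2}.
\]
For any $\sigma\geq2$ and any $\psi\in H^1(\R)$, the datum $e^{icx/2}\psi$ has $L=O(1)$ and $S=O(c)$ with respect to the endpoint parameters. It therefore scatters for all large $c$.
\end{remark}

\begin{remark}
We do not prove blow-up in Theorem~\ref{thm:main}(ii), nor uniqueness of the solution in the second alternative of Theorem~\ref{thm:threshold}. The models for Theorems~\ref{thm:threshold} and \ref{thm:near} are the results of Duyckaerts and Merle \cite{DMe}, Duyckaerts and Roudenko \cite{DR}, and Nakanishi and Schlag \cite{NS} for power nonlinearities.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

We follow the concentration-compactness and rigidity scheme of \cite{KM}, with new arguments for both halves.

For rigidity we use an interaction virial, as in \cite{PV,CGT,D1,DM}. Its time derivative is, up to a positive factor and localization errors, the derivative of the energy along a dilation that fixes both mass and momentum. Along this dilation the energy is a sum of three powers, two of which have coefficients of unknown sign. We remove the carrier frequency and replace the envelope by its complex conjugate. This leaves $L$ unchanged and reverses one of the two coefficients. For $\sigma\geq2$, it follows that the virial functional is positive throughout the well.

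For compactness we do not construct approximate solutions. We cut a sequence of solutions with large $L^6$ norm into time intervals of small norm, and find a concentrated wave in each. Testing Duhamel's formula shows that each such wave originates in the free evolution of the initial data. By Bessel's inequality only finitely many of them are distinct, so one weak limit has infinite norm. Weak limits at large scales solve the linear equation if $\sigma>2$ and the mass-critical equation if $\sigma=2$; a similar limit occurs for the generalized KdV equation in \cite{KKSV}. In the second case, the positivity of the virial functional places the limit within the range of Dodson's theorems \cite{D1,D2}. The limit with infinite norm therefore solves \eqref{eq:gdnls}, and minimizing its mass gives a compact solution.

These steps take place in $L^2$, the derivative in the nonlinearity being absorbed by the a priori $H^1$ bound. Convergence in $H^1$ is recovered afterwards from smoothing and maximal function estimates.

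\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:var} contains the variational and virial estimates, and Section~\ref{sec:comp} the compactness argument. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{thm:threshold} and \ref{thm:near} in Section~\ref{sec:near}.

\section{Preliminaries}\label{sec:prelim}

From now on $\sigma\geq2$ and $(\omega,c)$ is admissible. We write $\Delta=\partial_x^2$, $D=|\partial_x|$, $\|u\|_{6,I}=\|u\|_{L^6(I\times\R)}$, and $q(\xi)=\xi^2-c\xi+\omega\geq0$ for the symbol of $L$. Implicit constants may depend on $\sigma,\omega,c$ and on an $H^1$ bound for the functions involved. Time reversal means the symmetry $u(t,x)\mapsto\bar u(-t,-x)$, which preserves \eqref{eq:gdnls}, $M$, $P$, $L$, and $S$.

\subsection{The variational characterization}

\begin{lem}[\cite{FHI}]\label{lem:nehari}
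If $u\in H^1(\R)\setminus\{0\}$ and $L(u)=(\sigma+1)N(u)$, then $S(u)\geq d$, with equality only for $u\in\Orb$.
\end{lem}

Applying this to a multiple of $u$ gives
\begin{equation}\label{eq:sharp}
(\sigma+1)N(u)\leq L_*^{-\sigma}L(u)^{\sigma+1},\quad u\in H^1(\R).
\end{equation}
In particular,
\begin{equation}\label{eq:well}
\begin{aligned}
L(u)\leq L_*\ &\Longrightarrow\ S(u)\geq\tfrac{\sigma}{\sigma+1}L(u),\\
L(u)=L_*,\ S(u)\leq d\ &\Longrightarrow\ u\in\Orb.
\end{aligned}
\end{equation}
At the endpoint $\Orb$ does not meet $H^1(\R)$, and we put $\dist_{H^1}(u,\Orb)=\infty$.

\begin{lem}[\cite{LSS1}]\label{lem:hessian}
Let $c^2<4\omega$. The kernel of $S''(\phi)$ is spanned by $i\phi$ and $\phi'$. The space $H^1(\R)$ is the direct sum of this kernel, a line on which $S''(\phi)$ is negative, and a subspace on which $S''(\phi)$ is coercive.
\end{lem}

\subsection{Linear estimates}

If $w_t-i\Delta w=F$ on a time interval containing $t_0$, then
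\begin{align}
\|w\|_{L^\infty_tL^2_x\cap L^4_tL^\infty_x}&\lesssim\|w(t_0)\|_{L^2}+\|F\|_{L^{6/5}_{t,x}},\label{eq:strichartz}\\
\|D^{1/2}w\|_{L^\infty_xL^2_t}+\|D^{-1/4}w\|_{L^4_xL^\infty_t}&\lesssim\|w(t_0)\|_{L^2}+\|F\|_{L^1_tL^2_x},\label{eq:smooth0}\\
\|w\|_{L^\infty_t\dot H^{1/2}}+\|w_x\|_{L^\infty_xL^2_t}+\|D^{1/4}w\|_{L^4_xL^\infty_t}&\lesssim\|w(t_0)\|_{\dot H^{1/2}}+\|F\|_{L^1_xL^2_t}.\label{eq:smooth1}
\end{align}
The first is Strichartz's estimate. For the others see \cite{KPV1,KPV2}, and \cite{MR} for the retarded maximal estimate in \eqref{eq:smooth1}. The latter can also be obtained as follows. The first bound in \eqref{eq:smooth1}, applied on subintervals, puts $e^{-it\Delta}w$ in $V^2(\dot H^{1/2})\subset U^4(\dot H^{1/2})$ (see \cite{HHK}), and the homogeneous $L^4_xL^\infty_t$ estimate extends to $U^4$.

For $(t,x,\lambda,\xi)\in\R^2\times(0,\infty)\times\R$, define
\[
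(gu)(s,y):=\lambda^{1/2}e^{-i\lambda\xi y-i\lambda^2\xi^2s}u(t+\lambda^2s,\,x+\lambda y+2\lambda^2\xi s).
\]
Up to constant phases, these maps form a group of symmetries of the free equation, and they preserve the Strichartz norms. A \emph{frame} is a sequence $g_n$ of such maps. Two frames are \emph{equivalent} if $g_n(g_n')^{-1}$ converges, and \emph{orthogonal} if its parameters leave every compact set. One of the two holds along a subsequence. If $g_n,g_n'$ are orthogonal and $\ell,\ell'$ are free $L^2$ solutions, then $g_n^{-1}\ell$ and $(g_n')^{-1}\ell'$ are asymptotically orthogonal in $L^2_x$, and their product tends to zero in $L^3_{t,x}$.

\begin{lem}[Profile decomposition \cite{CK,BV,KV}]\label{lem:profile}
Let $\ell_n$ be free solutions with bounded mass. Along a subsequence, there are pairwise orthogonal frames $g_n^j$ and free solutions $\ell^j$ such that $g_n^j\ell_n(0)\rightharpoonup\ell^j(0)$ in $L^2$, $\sum_jM(\ell^j)\leq\limsup M(\ell_n)$, and
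\[
\lim_{J\to\infty}\limsup_{n\to\infty}\Bigl\|\ell_n-\sum_{j\leq J}(g_n^j)^{-1}\ell^j\Bigr\|_{6,\R}=0.
\]
\end{lem}

\subsection{The mass-critical equation}

Let $Q$ be the positive even solution of $Q''+Q^5=Q$ in $H^1(\R)$. It satisfies $\int Q'^2=\frac13\int Q^6$.

\begin{lem}[Dodson \cite{D1,D2}]\label{lem:dodson}
Let $v_0\in L^2(\R)$ and $\xi\in\R$. If $\xi\geq0$, or if $|\xi|M(v_0)^2<M(Q)^2$, then the solution of $iv_t+v_{xx}=\xi|v|^4v$ with $v(0)=v_0$ is global and belongs to $L^6(\R\times\R)$.
\end{lem}

\subsection{Well-posedness}

\begin{prop}[\cite{HO}]\label{prop:lwp}
For $u_0\in H^1(\R)$, equation \eqref{eq:gdnls} has a unique solution in $C([-T,T];H^1)\cap L^4([-T,T];W^{1,\infty})$, which depends continuously on $u_0$. The time $T$ and the norm of the solution in this space are controlled by $\|u_0\|_{H^1}$. The quantities $M,P,E$ are conserved.
\end{prop}

For two solutions in $L^\infty_tH^1\cap L^4_tW^{1,\infty}$, an integration by parts gives
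\begin{equation}\label{eq:difference}
\Bigl|\frac d{dt}\|u-v\|_{L^2}^2\Bigr|\lesssim(\|u_x\|_{L^\infty}+\|v_x\|_{L^\infty})\|u-v\|_{L^2}^2.
\end{equation}
It follows that the flow is weakly continuous: if solutions $u_n$ are bounded in $H^1$ on an interval containing $0$ and $u_n(0)\rightharpoonup u(0)$, then $u_n(t)\rightharpoonup u(t)$ on that interval. Indeed, a subsequence converges locally uniformly to a solution in the above class, and \eqref{eq:difference} identifies it.

By \eqref{eq:well}, a solution with $S\leq d$ that meets the level $L=L_*$ is a solitary wave. Hence $\W$, $\W\setminus\Orb$, and $\{S\leq d,\ L>L_*\}$ are invariant. Solutions in $\W$ are global, with an $H^1$ bound depending only on their mass.

\section{Variational analysis}\label{sec:var}

\subsection{Weak limits in the potential well}

\begin{lem}\label{lem:decouple}
Let $u_n$ be bounded in $H^1(\R)$, with $\limsup L(u_n)\leq L_*$ and $\limsup S(u_n)\leq d$.
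\begin{enumerate}[label=\textup{(\roman*)}]
\item If $u_n\rightharpoonup v$ in $H^1$, then $v\in\W$ and $S(v)\leq\limsup S(u_n)$. If in addition $c^2<4\omega$ and $S(v)=d$, then $u_n\to v$ in $H^1$.
\item If $\lambda_n\to\infty$, $\xi_n\to\xi$, and $\lambda_n^{1/2}e^{-i\lambda_n\xi_ny}u_n(\lambda_ny)\rightharpoonup v$ in $L^2$, then $q(\xi)M(v)\leq d$.
\item If $c^2<4\omega$, $L(u_n)\to L_*$, and $S(u_n)\to d$, then $\dist_{H^1}(u_n,\Orb)\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $w_n=u_n-v$ and $G(z)=|z|^{2\sigma}\bar z$. Since $w_n\to0$ locally uniformly, dominated convergence gives $G(u_n)-G(w_n)-G(v)\to0$ in $L^2$. Moreover, $G(w_n)$ and $\partial_xw_n$ tend weakly to zero in $L^2$. Therefore
\begin{equation}\label{eq:BL}
N(u_n)=N(v)+N(w_n)+o(1),\quad L(u_n)=L(v)+L(w_n)+o(1).
\end{equation}
Thus $L(v)\leq L_*$ and $\limsup L(w_n)\leq L_*$. By \eqref{eq:sharp},
\[
S(u_n)\geq S(v)+\tfrac\sigma{\sigma+1}L(w_n)-o(1).
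\]
This proves (i), because $L$ is equivalent to the square of the $H^1$ norm when $c^2<4\omega$.

(ii) We may assume $v\neq0$. Take a Schwartz function $f$ with $m:=2\re\langle v,f\rangle-M(f)>0$, and put $f_n=\lambda_n^{-1/2}e^{i\xi_nx}f(x/\lambda_n)$ and $w_n=u_n-f_n$. Then $L(u_n)-L(w_n)\to q(\xi)m\geq0$. Since $f_n$ is bounded in $H^1$ and tends to zero in $W^{1,\infty}$, we have $N(u_n)-N(w_n)\to0$. As in (i), $\liminf S(w_n)\geq0$, so $q(\xi)m\leq d$. Now let $f\to v$ in $L^2$.

(iii) We have $(\sigma+1)N(u_n)\to L_*$ and $|N(u_n)|\lesssim\|u_n\|_{L^\infty}^{2\sigma}$. After translations, any subsequence therefore has a weak limit point $v\neq0$. With $\theta=L(v)/L_*\in(0,1]$, \eqref{eq:BL} and \eqref{eq:sharp} give $1\leq\theta^{\sigma+1}+(1-\theta)^{\sigma+1}$. Hence $\theta=1$, the convergence is strong, and $v\in\Orb$ by \eqref{eq:well}.
\end{proof}

\subsection{Positivity of the virial functional}

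For $u\in H^1(\R)\setminus\{0\}$, write $u=e^{ikx}w$ with $k=P(u)/M(u)$, so that $P(w)=0$. Define
\[
A=\int|w_x|^2>0,\quad B=\frac1{\sigma+1}\int\rho^\sigma\im(\bar ww_x),\quad C=\frac k{\sigma+1}\int\rho^{\sigma+1}.
\]
The functions $u_\lambda(x):=e^{ikx}\lambda^{1/2}w(\lambda x)$ have the same mass and momentum as $u$, and
\begin{equation}\label{eq:dilation}
L(u_\lambda)=q(k)M+A\lambda^2,\quad S(u_\lambda)=q(k)M+A\lambda^2+B\lambda^{\sigma+1}+C\lambda^\sigma.
\end{equation}
We define the virial functional by
\[
V(u):=\frac{d}{d\lambda}S(u_\lambda)\Big|_{\lambda=1}=2A+(\sigma+1)B+\sigma C.
\]
When $c^2<4\omega$, we have $V(\phi)=0$ because $S'(\phi)=0$. Let $b=\Phi^{2\sigma}/(2\sigma+2)$, and let $\bar b$ be its mean with respect to $\Phi^2dx$. By \eqref{eq:profile},
\begin{equation}\label{eq:Bphi}
B(\phi)=-2\int\Phi^2(b-\bar b)^2<0.
\end{equation}

\begin{prop}\label{prop:positive}
If $u\in\W\setminus\Orb$ and $u\neq0$, then $V(u)>0$.
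\end{prop}

\begin{proof}
Suppose that $V(u)\leq0$. By \eqref{eq:well}, $L(u)<L_*$. Replacing $w$ by $\bar w$ preserves $M,k,A,C$, and hence $L$, and changes $B$ into $-B$. If $B>0$, this lowers both $S$ and $V$. We may therefore assume that $B\leq0$. Since $\sigma\geq2$, the function
\begin{equation}\label{eq:h}
\lambda^{1-\sigma}\frac d{d\lambda}S(u_\lambda)=2A\lambda^{2-\sigma}+(\sigma+1)B\lambda+\sigma C
\end{equation}
is nonincreasing, so it is nonpositive for $\lambda\geq1$. By \eqref{eq:dilation}, there is $\lambda_1>1$ with $L(u_{\lambda_1})=L_*$, and $S(u_{\lambda_1})\leq S(u)\leq d$. Hence $u_{\lambda_1}\in\Orb$. At the endpoint this is impossible. Otherwise \eqref{eq:Bphi} gives $B<0$, so \eqref{eq:h} is negative for $\lambda>1$. Then $S(u_{\lambda_1})<d$, a contradiction.
\end{proof}

\begin{lem}\label{lem:subcritical}
Let $\sigma=2$, $\xi<0$, and $m>0$. If $q(\xi)m\leq d$, then $|\xi|m^2<M(Q)^2$.
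\end{lem}

\begin{proof}
Suppose not, and let $u=e^{i\xi x}(m\lambda/M(Q))^{1/2}Q(\lambda x)$. Then $k=\xi$, $B=0$, and
\[
A+C=\frac{m\lambda^2}{M(Q)}\Bigl(\int Q'^2-\frac{|\xi|m^2}{3M(Q)^2}\int Q^6\Bigr)\leq0.
\]
Thus $S(u)\leq d$ and $V(u)\leq0$. Since $d<L_*$, we also have $L(u)<L_*$ for small $\lambda$. This contradicts Proposition~\ref{prop:positive}.
\end{proof}

\subsection{The interaction virial}

Solutions of \eqref{eq:gdnls} satisfy, in the sense of distributions,
\[
\rho_t+\partial_x\Bigl(2p+\frac{\rho^{\sigma+1}}{\sigma+1}\Bigr)=0,\quad
p_t+\partial_x\Bigl(2|u_x|^2-\frac12\rho_{xx}+\rho^\sigma p\Bigr)=0.
\]
Fix an even $\chi\in C_c^\infty(\R;[0,1])$ equal to one near the origin. For $R\geq1$, let $\chi_R=\chi(\cdot/R)$, $a_R(x)=\int_0^x\chi_R$, and
\[
I_R(u):=\iint a_R(x-y)p(x)\rho(y)\,dx\,dy.
\]
This functional is bounded and Lipschitz on bounded subsets of $H^1$, and it is invariant under translations and phase rotations. Along a solution, $\frac d{dt}I_R(u)=\D_R(u)$, where
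\begin{align*}
\D_R(u):={}&\iint\chi_R(x-y)\Bigl[\bigl(2|u_x|^2+\rho^\sigma p\bigr)(x)\rho(y)-p(x)\Bigl(2p+\frac{\rho^{\sigma+1}}{\sigma+1}\Bigr)(y)\Bigr]dx\,dy\\
&-\frac12\iint\chi_R''(x-y)\rho(x)\rho(y)\,dx\,dy.
\end{align*}
Replacing $\chi_R$ by $1$, and using $\int|u_x|^2=A+k^2M$ and $\int\rho^\sigma p=(\sigma+1)(B+C)$, we get
\begin{equation}\label{eq:Dinfty}
\D_\infty(u)=M\bigl(2A+(\sigma+1)(B+C)-C\bigr)=M(u)V(u).
\end{equation}

We call a subset of $H^1$ \emph{$L^2$-compact modulo translations} if every sequence in it has a subsequence that converges in $L^2$ after translations.

\begin{lem}\label{lem:rigidity}
Let $\mathcal K\subset\W$ be $L^2$-compact modulo translations, and suppose that its elements have the same positive mass. For every $\varepsilon_0>0$ there exist $R_0,c_0>0$ such that $\D_R(u)\geq c_0$ whenever $R\geq R_0$, $u\in\mathcal K$, and $\dist_{H^1}(u,\Orb)\geq\varepsilon_0$.
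\end{lem}

\begin{proof}
Otherwise there are such $u_n$, and $R_n\to\infty$, with $\limsup\D_{R_n}(u_n)\leq0$. After translations, we may assume that $u_n\to v\neq0$ in $L^2\cap L^\infty$ and weakly in $H^1$. By Lemma~\ref{lem:decouple}(i), $v\in\W\setminus\Orb$. The densities $\rho_n$, $p_n$, $\rho_n^\sigma p_n$, and $\rho_n^{\sigma+1}$ are tight in $L^1$, and their integrals converge to those for $v$. The term containing $\chi_{R_n}''$ tends to zero. The remaining term is nonnegative, and its lower limit is at least $2\|v_x\|_{L^2}^2M(v)$. Hence $\liminf\D_{R_n}(u_n)\geq M(v)V(v)$, which is positive by Proposition~\ref{prop:positive}.
\end{proof}

\section{Compactness analysis}\label{sec:comp}

\subsection{Space-time bounds and scattering}

Write $F(u):=|u|^{2\sigma}u_x$.

\begin{lem}\label{lem:small}
Let $u$ be a solution on $I$ that is bounded in $H^1$. There exists $\eta_0>0$, depending only on this bound, such that if $\|u\|_{6,I}\leq\eta\leq\eta_0$ and $t_0\in I$, then on $I$
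\begin{gather*}
\|u\|_{L^4_tL^\infty_x}+\|F(u)\|_{L^1_tL^2_x}\lesssim1,\\
\|F(u)\|_{L^{6/5}_{t,x}}+\|u-e^{i(t-t_0)\Delta}u(t_0)\|_{L^6_{t,x}\cap L^\infty_tL^2_x}\lesssim\eta^2.
\end{gather*}
\end{lem}

\begin{proof}
Let $Z=\|u\|_{L^4_tL^\infty_x}$. The $H^1$ bound gives $|F(u)|\lesssim|u|^4|u_x|$, so
\[
\|F(u)\|_{L^{6/5}_{t,x}}\lesssim\|u\|_{L^{24/5}_tL^{12}_x}^4\leq\eta^2Z^2,\qquad\|F(u)\|_{L^1_tL^2_x}\lesssim Z^4.
\]
By \eqref{eq:strichartz}, $Z\lesssim1+\eta^2Z^2$, and a continuity argument gives $Z\lesssim1$. The remaining bounds follow from \eqref{eq:strichartz}.
\end{proof}

\begin{lem}\label{lem:scatter}
If a solution $u$ is bounded in $H^1$ on $[0,\infty)$ and $\|u\|_{6,[0,\infty)}<\infty$, then $u$ scatters forward in time. The initial data of such solutions form an open subset of $H^1(\R)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:small}, $F(u)\in L^1_tL^2_x$. Hence $e^{-it\Delta}u(t)$ converges in $L^2$ to some $u_+\in H^1$, and consequently $\|u(t)\|_{L^\infty}\to0$. It remains to show that the high frequencies of $u(t)$ are uniformly small in $H^1$.

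Let $P_K$ denote the Littlewood--Paley projections. Following Koch and Tzvetkov \cite{KT}, for dyadic $K>1$ we split $[0,\infty)$ into $O(K)$ intervals on which $\|F(u)\|_{L^1_tL^2_x}\leq K^{-1}$. Applying \eqref{eq:smooth0} on each of them gives
\[
\|P_Ku\|_{L^4_xL^\infty_t}^4\lesssim K\,(K^{1/4}K^{-1})^4=K^{-2}.
\]
Also $P_{\leq1}u\in L^4_xL^\infty_t$ by \eqref{eq:smooth0}. Thus $u\in L^4_xL^\infty_t\cap L^\infty_{t,x}$, and dominated convergence yields
\[
\mu:=\|u\|_{L^{2\sigma}_xL^\infty_t([T,\infty))}\to0\quad\text{as }T\to\infty.
\]
Fix $T$ with $\mu$ small. On a bounded interval $[T,T']$, consider the norm
\[
\|w\|_X:=\|w\|_{L^\infty_t\dot H^{1/2}}+\|w_x\|_{L^\infty_xL^2_t}+\|P_{>1}w\|_{L^{2\sigma}_xL^\infty_t},
\]
which is finite for $u$ by Proposition~\ref{prop:lwp}. It is bounded by the right side of \eqref{eq:smooth1}. For the last term this follows by interpolating, at each frequency $K$, between $L^4_xL^\infty_t$ and $L^\infty_{t,x}$, which gains a factor $K^{-1/(2\sigma)}$. Since $\|F(u)\|_{L^1_xL^2_t}\leq\mu^{2\sigma}\|u\|_X$, we obtain $\|u\|_X\lesssim1$, uniformly in $T'$.

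Now let $w=u(\cdot,\cdot+h)-u$. We have $\|P_{\leq1}w\|_{L^{2\sigma}_xL^\infty_t}\lesssim|h|$, and therefore
\[
\|F(u(\cdot,\cdot+h))-F(u)\|_{L^1_xL^2_t}\lesssim\mu^{2\sigma}\|w\|_X+\mu^{2\sigma-1}(\|w\|_X+|h|).
\]
It follows that $\sup_{t\geq T}\|w(t)\|_{\dot H^{1/2}}\lesssim\|w(T)\|_{\dot H^{1/2}}+|h|$. Squaring and integrating against $h^{-2}dh$ over $(0,1/K)$ gives
\[
\sup_{t\geq T}\int_{|\xi|>K}\xi^2|\hat u(t,\xi)|^2d\xi\lesssim\int\xi^2\min\Bigl\{1,\frac{|\xi|}K\Bigr\}|\hat u(T,\xi)|^2d\xi+\frac1K.
\]
The right side tends to zero as $K\to\infty$, so $u$ scatters.

For openness, let $H$ exceed $\sup_t\|u(t)\|_{H^1}$ and let $\eta$ be small. If $T$ is large and $f$ is close to $u(T)$, then $\|f\|_{H^1}\leq H$ and $e^{it\Delta}f$ has norm at most $\eta$ in $(L^6\cap L^\infty)([0,\infty)\times\R)$. Let $v$ be the solution with data $f$, and consider an interval $[0,T']$ on which $\|v\|_{L^\infty_tH^1}\leq2H$ and $\|v\|_6\leq2\eta$. Lemma~\ref{lem:small} gives $\|v\|_6\leq3\eta/2$ there and, by the Gagliardo--Nirenberg inequality, $\|v\|_{L^\infty_{t,x}}\lesssim\eta$. Then $|N(v)|\lesssim\eta^{2\sigma}$, and conservation of $M$ and $E$ gives $\|v\|_{L^\infty_tH^1}\leq3H/2$. By continuity these bounds hold on $[0,\infty)$. Continuous dependence on $[0,T]$ completes the proof.
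\end{proof}

\subsection{Extraction of a non-scattering limit}

\begin{prop}\label{prop:extract}
Let $u_n$ be solutions in $\W$ with bounded mass and $\|u_n\|_{6,[0,\infty)}\to\infty$. Along a subsequence, there exist $t_n\geq0$, $x_n\in\R$, $\psi\in L^2(\R)$, and a solution $U$ in $\W$ such that
\begin{alignat}{2}
u_n(t_n,\cdot+x_n)&\rightharpoonup U(0)\ \text{ in }H^1,&\qquad \|U\|_{6,[0,\infty)}&=\infty,\label{eq:extract1}\\
\bigl(e^{it_n\Delta}u_n(0)\bigr)(\cdot+x_n)&\rightharpoonup\psi\ \text{ in }L^2,&M(\psi)&=M(U).\label{eq:extract2}
\end{alignat}
\end{prop}

We begin by describing the limit of $u_n$ in an arbitrary frame. Fix a small $\eta\leq\eta_0$, and define $0=T_n^0<T_n^1<\cdots$ by $\|u_n\|_{6,[T_n^{k-1},T_n^k]}=\eta$. For each $k$, the time $T_n^k$ exists for all large $n$. Let $g_n$ be a frame with parameters $(t_n,x_n,\lambda_n,\xi_n)$. Along a subsequence, we may assume that
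\[
s_n^k:=\lambda_n^{-2}(T_n^k-t_n)\to s^k\in[-\infty,\infty]\quad\text{for every }k,
\]
that $\lambda_n$ and $\xi_n$ have limits in the extended real line, and that
\[
\bigl(g_ne^{it\Delta}u_n(0)\bigr)\big|_{s=0}\rightharpoonup\psi\quad\text{in }L^2.
\]
Set $J^k=(s^{k-1},s^k)$ and $J=(s^0,\sup_ks^k)$.

\begin{lem}\label{lem:frame}
Suppose that $J\neq\emptyset$. Along a subsequence, $g_nu_n(s)\rightharpoonup U(s)$ in $L^2$ for every $s\in J$. If $U\not\equiv0$, then $M(U(s))=M(\psi)$ on $J$, and either $\|U\|_{6,J}<\infty$ or $g_n$ is equivalent to the frame $(t_n,x_n,1,0)$.
\end{lem}

\begin{proof}
The function $v_n=g_n u_n$ solves $\partial_sv_n-i\Delta v_n=-F_n$, where
\[
F_n=\bigl(\lambda_n^{-1/2}|v_n|\bigr)^{2\sigma-4}|v_n|^4\,d_n,\qquad d_n:=i\xi_nv_n+\lambda_n^{-1}\partial_yv_n=g_n(\partial_xu_n).
\]
The factor $\lambda_n^{-1/2}|v_n|$ is bounded, and $d_n$ is bounded in $L^\infty_sL^2_y$. By Lemma~\ref{lem:small}, on each interval $(s_n^0,s_n^k)$ the sequence $v_n$ is bounded in $L^\infty_sL^2_y\cap L^4_sL^\infty_y$, and $F_n$ is bounded in $L^{6/5}_{s,y}\cap L^1_sL^2_y$. Let $F_\infty$ be a weak limit of $F_n$. Free $L^2$ solutions belong to $L^6_{s,y}$, so we may pass to the weak limit in Duhamel's formula started at $s_n^0$. This gives $v_n(s)\rightharpoonup U(s)$, where
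\begin{equation}\label{eq:duhamel}
U(s)=e^{is\Delta}\psi-\int_{s^0}^se^{i(s-s')\Delta}F_\infty(s')\,ds',\quad s\in J,
\end{equation}
and $F_\infty\in L^{6/5}((s^0,s)\times\R)$ for each $s\in J$. In particular, $M(U(s))\to M(\psi)$ as $s\downarrow s^0$, also when $s^0=-\infty$.

If $\lambda_n\to0$ or $|\xi_n|\to\infty$, the bound on $d_n$ forces $U=0$. So we may assume that $\xi_n\to\xi\in\R$ and $\lambda_n\to\lambda\in(0,\infty]$. If $\lambda<\infty$, then $g_n$ is equivalent to $(t_n,x_n,1,0)$. By weak continuity of the flow, $U$ is then the image of a solution of \eqref{eq:gdnls} under a fixed symmetry, and its mass is constant.

Let $\lambda=\infty$. By \eqref{eq:smooth0}, $v_n$ is locally bounded in $L^2_sH^{1/2}_y$, and $\partial_sv_n$ is locally bounded in $L^1_sH^{-2}_y$. The Aubin--Lions--Simon lemma gives $v_n\to U$ in $L^2_{\rm loc}(J\times\R)$. Interpolating with the bound in $L^{24/5}_sL^{12}_y$, we see that $|v_n|^4\to|U|^4$ locally in $L^1_sL^2_y$. Moreover, $d_n\to i\xi U$ weak-$*$ in $L^\infty_sL^2_y$.

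If $\sigma>2$, the first factor in $F_n$ is bounded and tends to zero locally in measure. Hence $F_\infty=0$, and $U$ is a free solution. If $\sigma=2$, then $F_\infty=i\xi|U|^4U$, so $U$ is a strong solution of
\[
iU_s+U_{yy}=\xi|U|^4U.
\]
By Lemma~\ref{lem:decouple}(ii), $q(\xi)M(U)\leq d$. Lemmas~\ref{lem:subcritical} and \ref{lem:dodson} now give $\|U\|_{6,J}<\infty$. In both cases the mass of $U$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extract}]
Fix $k$, and let $\ell_n$ be the free solution that agrees with $u_n$ at time $T_n^{k-1}$. By Lemma~\ref{lem:small},
\begin{equation}\label{eq:close}
\|u_n-\ell_n\|_{6,[T_n^{k-1},T_n^k]}\lesssim\eta^2.
\end{equation}
Apply Lemma~\ref{lem:profile} to $\ell_n$, and let $K_j$ be the limit of the interval $[T_n^{k-1},T_n^k]$ in the $j$th frame. By orthogonality and \eqref{eq:strichartz},
\[
\eta^6\lesssim\sum_j\|\ell^j\|_{6,K_j}^6\lesssim\sup_j\|\ell^j\|_{6,K_j}^4.
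\]
So there is a frame $g_n^{(k)}$ in which the weak limit of $\ell_n$ has norm $\gtrsim\eta^{3/2}$ on $J^k$. After a fixed time shift of this frame, we may assume that $0\in J^k$, so that $t_n\geq0$.

Denote by $U^{(k)}$ and $\psi^{(k)}$ the limits associated with $g_n^{(k)}$ by Lemma~\ref{lem:frame}. Since $\eta^2\ll\eta^{3/2}$, \eqref{eq:close} gives
\begin{equation}\label{eq:lower}
\|U^{(k)}\|_{6,J^k}\gtrsim\eta^{3/2}.
\end{equation}
On $J^k$ we have $\|U^{(k)}\|_{L^4_sL^\infty_y}\lesssim1$, so H\"older's inequality yields
\[
M(\psi^{(k)})=M(U^{(k)})\gtrsim\|U^{(k)}\|_{6,J^k}^6\gtrsim\eta^9,
\]
uniformly in $k$.

Pass to a diagonal subsequence along which any two of the frames $g_n^{(k)}$ are equivalent or orthogonal. All the $\psi^{(k)}$ are weak limits of the same sequence of free solutions $e^{it\Delta}u_n(0)$. By Bessel's inequality, the sum of $M(\psi^{(k)})$ over pairwise orthogonal frames is at most $\sup_nM(u_n)$. Hence there are only finitely many equivalence classes, and one of them contains infinitely many $k$.

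Fix a frame in this class, with limit $U$. The limits in the other frames of the class differ from $U$ by fixed symmetries. Thus \eqref{eq:lower} holds for $U$ on infinitely many disjoint intervals, and $\|U\|_{6,J}=\infty$. By Lemma~\ref{lem:frame}, we may replace the frame by $(t_n,x_n,1,0)$, and \eqref{eq:extract2} holds. By Lemma~\ref{lem:decouple}(i), $U$ is the restriction of a global solution in $\W$. Its $L^6$ norm is finite on bounded time intervals and on $(s^0,s)$ for each $s\in J$. This proves \eqref{eq:extract1}.
\end{proof}

\subsection{Compactness of minimal solutions}

\begin{lem}\label{lem:compact}
Let $u$ be a solution in $\W$ with $\|u\|_{6,[0,\infty)}=\infty$. Suppose that $M(U)\geq M(u)$ for every solution $U$ such that $\|U\|_{6,\R}=\infty$ and $U(0)$ is a weak limit of functions $u(\tau_n,\cdot+y_n)$. Then $\{u(t):t\geq0\}$ is $L^2$-compact modulo translations.
\end{lem}

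\begin{proof}
It suffices to consider a sequence of times $\tau_n\to\infty$. The $L^6$ norms of $u(\tau_n+\cdot)$ on both $[0,\infty)$ and $(-\infty,0]$ tend to infinity. Proposition~\ref{prop:extract} and time reversal give $t_n^-\leq0\leq t_n^+$, $x_n^\pm$, and $\psi^\pm$ such that
\[
\bigl(e^{it_n^\pm\Delta}u(\tau_n)\bigr)(\cdot+x_n^\pm)\rightharpoonup\psi^\pm,\qquad M(\psi^\pm)\geq M(u).
\]
Both limits are therefore strong in $L^2$, and
\[
\bigl(e^{i(t_n^+-t_n^-)\Delta}\psi^-\bigr)(\cdot+x_n^+-x_n^-)\to\psi^+\neq0\quad\text{in }L^2.
\]
By dispersion, $t_n^+-t_n^-$ is bounded. Hence $t_n^+$ is bounded, and $u(\tau_n,\cdot+x_n^+)$ has a subsequence that converges in $L^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We prove the following uniform version of part (i).

\begin{thm}\label{thm:uniform}
Let $M_0>0$, and let $d_0<d$; at the endpoint, $d_0=d$ is also allowed. Then $\|u\|_{6,\R}$ is uniformly bounded over all solutions with data in
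\[
\mathcal A:=\{u\in\W:M(u)\leq M_0,\ S(u)\leq d_0\}.
\]
\end{thm}

\begin{proof}
The set $\mathcal A$ is invariant under the flow, translations, and time reversal. It is weakly closed by Lemma~\ref{lem:decouple}(i), and it is at a positive distance from $\Orb$.

Suppose that the conclusion fails. By Proposition~\ref{prop:extract}, $\mathcal A$ contains a solution with infinite $L^6$ norm. Let $m_*$ be the infimum of the masses of such solutions. Applying Proposition~\ref{prop:extract} to a minimizing sequence, after time reversal if necessary, we obtain a solution $u$ in $\mathcal A$ with $M(u)=m_*$ and $\|u\|_{6,[0,\infty)}=\infty$. In particular $m_*>0$.

By minimality, Lemma~\ref{lem:compact} applies to $u$. Lemma~\ref{lem:rigidity} then gives $R,c_0>0$ such that
\[
\frac d{dt}I_R(u(t))\geq c_0\quad\text{for all }t\geq0.
\]
This is impossible, because $I_R(u(t))$ is bounded.
\end{proof}

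\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) follows from Theorem~\ref{thm:uniform} and Lemma~\ref{lem:scatter}. In part (ii), $L(u(t))>L_*$ throughout the lifespan. If $u$ scattered in either direction, then $N(u(t))\to0$, and hence $S(u_0)=\lim L(u(t))\geq L_*>d$. This contradicts the hypothesis.
\end{proof}

\section{Proofs of Theorems \ref{thm:threshold} and \ref{thm:near}}\label{sec:near}

In this section $c^2<4\omega$, and we write $\delta(u):=\dist_{H^1}(u,\Orb)$.

\subsection{The virial near the solitary wave}

\begin{lem}\label{lem:local}
There exist $\varepsilon_0,R_0>0$ such that, if $u\in\W$, $\delta(u)\leq\varepsilon_0$, and $R\geq R_0$, then
\[
\delta(u)\lesssim\D_R(u)\qquad\text{and}\qquad\delta(u)\lesssim\dist_{L^2}(u,\Orb).
\]
\end{lem}

\begin{proof}
After a translation and a phase rotation, $u=\phi+f$ with $\|f\|_{L^2}=\dist_{L^2}(u,\Orb)$. Then $f$ is $L^2$-orthogonal to $i\phi$ and $\phi'$, and $\|f\|_{H^1}\to0$ as $\delta(u)\to0$.

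Let $Y=\partial_\lambda\phi_\lambda|_{\lambda=1}$, with the dilation of \eqref{eq:dilation}; this is a Schwartz function. Since $S'(\phi)=0$, \eqref{eq:h} and \eqref{eq:Bphi} give
\[
S''(\phi)(Y,Y)=2(2-\sigma)A(\phi)+(\sigma+1)B(\phi)<0.
\]
Put $\beta=S''(\phi)(Y,f)$, so that $|\beta|\lesssim\|f\|_{L^2}$. By Lemma~\ref{lem:hessian}, $S''(\phi)$ is coercive, modulo its kernel, on the $S''(\phi)$-orthogonal complement of $Y$. Hence, for some constant $C_1$,
\[
\|f\|_{H^1}^2\lesssim S''(\phi)(f,f)+C_1\beta^2.
\]
The inequality $S(u)\leq S(\phi)$ gives $S''(\phi)(f,f)\leq o(\|f\|_{H^1}^2)$. Therefore $\|f\|_{H^1}\lesssim|\beta|$, which proves the second assertion.

Differentiating the identity $V(u)=S'(u)[\partial_\lambda u_\lambda|_{\lambda=1}]$ at $\phi$, first in Schwartz directions and then by density, we find $V(u)=\beta+O(\|f\|_{H^1}^2)$. Since $V(u)\geq0$ by Proposition~\ref{prop:positive}, it follows that $V(u)\gtrsim\|f\|_{H^1}$.

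Finally, $\D_R(\phi)=0$ for every $R$, because $I_R$ is constant along the solitary wave. The second differentials of $\D_R$ are bounded near $\phi$, uniformly in $R$. By dominated convergence, $\D_R'(\phi)\to\D_\infty'(\phi)$ in $H^{-1}$ as $R\to\infty$. Thus \eqref{eq:Dinfty} gives
\[
\D_R(u)\geq M(u)V(u)-o_{R\to\infty}(1)\|f\|_{H^1}-O(\|f\|_{H^1}^2)\gtrsim\|f\|_{H^1}\geq\delta(u).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:converge}
Let $u$ be a solution in $\W\setminus\Orb$ with $\|u\|_{6,[0,\infty)}=\infty$. Then $\delta(u(t))$ decays exponentially as $t\to\infty$, and $u$ scatters backward in time.
\end{prop}

\begin{proof}
Let $U$ be as in the hypothesis of Lemma~\ref{lem:compact}. By Lemma~\ref{lem:decouple}(i), $U$ lies in $\W$, and Theorem~\ref{thm:uniform} forces $S(U)=d$. The convergence to $U(0)$ is then strong, so $M(U)=M(u)$. Hence the forward orbit of $u$ is $L^2$-compact modulo translations.

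Fix a large $R$, and set $z(t)=I_R(\phi)-I_R(u(t))$. By Lemmas~\ref{lem:rigidity} and \ref{lem:local} and the Lipschitz continuity of $I_R$,
\[
|z(t)|\lesssim\delta(u(t))\lesssim-z'(t),\quad t\geq0.
\]
As $z$ is bounded, $\delta(u(t))$ is integrable. Hence $z$ decreases to zero, and $z\lesssim-z'$. For some $\nu>0$ we obtain
\[
\int_t^\infty\delta(u(s))\,ds\lesssim z(t)\lesssim e^{-\nu t}.
\]
Comparing $u$ with the solitary wave closest to it at time $s$, \eqref{eq:difference} gives $\dist_{L^2}(u(t),\Orb)\lesssim\delta(u(s))$ for $s\in[t,t+1]$. Thus $\dist_{L^2}(u(t),\Orb)\lesssim e^{-\nu t}$. Lemma~\ref{lem:decouple}(i) now shows that $\delta(u(t))\to0$, and Lemma~\ref{lem:local} gives the exponential rate.

If also $\|u\|_{6,(-\infty,0]}=\infty$, the same argument applies as $t\to-\infty$. For large $R$, the function $z$ is then strictly decreasing on $\R$ and tends to zero at both ends, which is absurd. So $u$ scatters backward by Lemma~\ref{lem:scatter}.
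\end{proof}

\subsection{Solutions leaving the solitary wave}

\begin{lem}\label{lem:exit}
Let $\varepsilon_1>0$ be sufficiently small. Let $v_n$ be solutions on $[a_n,0]$, with $a_n\to-\infty$, such that
\[
\limsup S(v_n)\leq d,\quad L(v_n(0))\leq L_*,\quad\sup_{[a_n,0]}\delta(v_n(t))=\delta(v_n(0))=\varepsilon_1.
\]
Then, after translations and along a subsequence, $v_n(0)\to U(0)$ in $H^1$, where $U$ is a solution in $\W\setminus\Orb$ with $S(U)=d$. This solution scatters forward in time and approaches $\Orb$ exponentially as $t\to-\infty$.
\end{lem}

\begin{proof}
Let $y_n(t)$ be the center of a point of $\Orb$ closest to $v_n(t)$, and translate so that $y_n(0)=0$. Since $\partial_tv_n$ is bounded in $H^{-1}$ and $\varepsilon_1$ is small, $y_n(t)-y_n(t')$ is uniformly bounded when $|t-t'|$ is less than a fixed constant. Hence $y_n(t)$ is bounded for each $t\leq0$.

Let $U(0)$ be a weak limit of $v_n(0)$. It belongs to $\W$ by Lemma~\ref{lem:decouple}(i). By weak continuity of the flow, $\delta(U(t))\leq\varepsilon_1$ for all $t\leq0$, so $\|U\|_{6,(-\infty,0]}=\infty$. Theorem~\ref{thm:uniform} forces $S(U)=d$, and the convergence is therefore strong. Thus $\delta(U(0))=\varepsilon_1$ and $U(0)\notin\Orb$. We conclude by Proposition~\ref{prop:converge} and time reversal.
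\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
The alternative follows from Lemma~\ref{lem:scatter} and Proposition~\ref{prop:converge}. To see that the second case occurs, let $u_n(0)=(1-1/n)\phi$. These solutions scatter by Theorem~\ref{thm:main}, so there is a first time $\tau_n>0$ at which $\delta(u_n(\tau_n))=\varepsilon_1$. By continuous dependence, $\tau_n\to\infty$. Lemma~\ref{lem:exit}, applied to $u_n(\tau_n+\cdot)$, provides the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:near}]
Suppose that the statement fails for some $\kappa>0$. Then there are solutions $u_n$ that do not scatter forward, with $\delta(u_n(0))\to0$, and times $t_n>0$ such that $\|\partial_xu_n(t_n)\|_{L^2}^2\leq\|\phi'\|_{L^2}^2-\kappa$. By the conservation laws, $S(u_n)\to d$ and, for large $n$,
\[
L(u_n(t_n))\leq L_*-\kappa/2.
\]
Choose positive $\kappa_n\to0$ with $L(u_n(0))\geq L_*-\kappa_n$, and let $s_n$ be the last time in $[0,t_n]$ at which $L(u_n)\geq L_*-\kappa_n$. Then $L(u_n)<L_*$ on $[s_n,t_n]$, and $\delta(u_n(s_n))\to0$ by Lemma~\ref{lem:decouple}(iii).

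Take $\varepsilon_1$ so small that $\delta(u)\leq\varepsilon_1$ implies $L(u)>L_*-\kappa/2$. There is a first time $\tau_n\in(s_n,t_n)$ with $\delta(u_n(\tau_n))=\varepsilon_1$, and $\tau_n-s_n\to\infty$ by continuous dependence. By Lemma~\ref{lem:exit}, a subsequence of translates of $u_n(\tau_n)$ converges in $H^1$ to the initial datum of a solution that scatters forward and has finite $L^6$ norm on $[0,\infty)$. By the openness in Lemma~\ref{lem:scatter}, some $u_n$ scatters forward, a contradiction.
\end{proof}

\end{document}
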